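\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tabularx,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\crk}{\mathsf{cr}}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\polyn}{n^{\Oh(1)}}
\newcommand{\CRD}{\textsc{Cycle Rank Deletion}}

\title{Computing Cycle Rank is Fixed-Parameter Tractable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cycle rank of a digraph, introduced by Eggan in 1963, is the directed counterpart of treedepth.
We show how to decide in time $2^{2^{\Oh(r)}}\cdot\polyn$ whether an $n$-vertex digraph has cycle rank at most $r$.
This settles a question from 2012; so far not even a fixed-parameter approximation was known.
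We also show that the double-exponential dependence on $r$ is optimal under the Exponential Time Hypothesis, although treedepth can be computed in time $2^{\Oh(r^2)}\cdot n$.
The algorithm extends to deleting $k$ vertices so that the cycle rank drops to $r$, which for $r=0$ is \textsc{Directed Feedback Vertex Set}.
G\"oke, Marx and Mnich noted that no fixed-parameter algorithm is known for the corresponding deletion problem for directed treewidth.
We prove that problem $\mathsf{W}[1]$-hard for every fixed positive width.
\end{abstract}

\section{Introduction}

Two basic algorithmic questions accompany every width measure: can we recognize graphs of small width, and can we recognize graphs that have small width after deleting a few vertices?
For treewidth, the fixed-parameter algorithms of Bodlaender~\cite{Bod} and of Fomin et al.~\cite{FLMS} answer both.
Much less is known for digraphs.
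The lowest case of the deletion question is \textsc{Directed Feedback Vertex Set} (DFVS), which Chen et al.~\cite{CLLOR} proved fixed-parameter tractable.
G\"oke, Marx and Mnich~\cite{GMM} extended this to deleting $k$ vertices so that all remaining cycles are short.
They presented their algorithm as a step towards directed treewidth, and pointed out that no fixed-parameter algorithm is known for deletion to bounded directed treewidth.

In this paper we study both questions for directed treewidth and for a much older measure, the \emph{cycle rank} $\crk(G)$.
Suppose that in each round we may delete one vertex from every strong component of $G$.
Then $\crk(G)$ is the least number of rounds needed to make $G$ acyclic.
Eggan~\cite{Egg} introduced it to study the star height of regular languages.
On bidirected graphs it equals the treedepth minus one.

\begin{center}
\fbox{\begin{tabularx}{0.95\textwidth}{rX}
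\multicolumn{2}{l}{\CRD\qquad\textit{Parameter:} $k+r$.}\\
\textit{Input:} & A digraph $G$ and integers $k,r\ge0$.\\
\textit{Task:} & Find a set $S$ of at most $k$ vertices with $\crk(G-S)\le r$, if there is one.
\end{tabularx}}
\end{center}

For $r=0$ this is DFVS, and for $k=0$ it is the problem of computing the cycle rank.
The latter is $\mathsf{NP}$-complete~\cite{Gru} and solvable in time $n^{\Oh(r)}$.
Whether it is fixed-parameter tractable was asked by Giannopoulou, Hunter and Thilikos~\cite{GHT}; see also Gruber~\cite{Gru}.
Hatzel, Kwon, Lee and Wiederrecht~\cite{HKLW} repeated the question and noted that a fixed-parameter approximation within any function of $r$ is open as well.
Recently, Kim, Kwon and Lee~\cite{KKL} gave a fixed-parameter algorithm for semi-complete digraphs.

\subsection{Our contributions}

We answer the question for all digraphs.

\begin{theorem}\label{thm:main}
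\CRD{} can be solved deterministically in time $2^{(k+1)^{\Oh(1)}\cdot2^{\Oh(r)}}\cdot\polyn$.
In particular, one can decide whether $\crk(G)\le r$, and find a corresponding elimination forest, in time $2^{2^{\Oh(r)}}\cdot\polyn$.
\end{theorem}

Treedepth at most $r$ can be recognized in time $2^{\Oh(r^2)}\cdot n$~\cite{RRSS}, so one might expect that the second exponential can be removed.
Under the Exponential Time Hypothesis (ETH) it cannot.

\begin{theorem}\label{thm:lower}
Unless ETH fails, no algorithm decides whether $\crk(G)\le r$ in time $2^{2^{o(r)}}\cdot\polyn$.
\end{theorem}

For directed treewidth, the answer to the deletion question is negative.
Width $0$ is again DFVS, and we show that every other width is hard.

\begin{theorem}\label{thm:deletion}
For every fixed $w\ge1$, deciding whether a digraph has directed treewidth at most $w$ after deleting at most $k$ vertices is $\mathsf{W}[1]$-hard parameterized by $k$.
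Unless ETH fails, it cannot be done in time $f(k)\cdot n^{o(k)}$ for any computable function $f$.
\end{theorem}

The literature contains several slightly different definitions of directed treewidth.
Theorem~\ref{thm:deletion} holds for all five that are compared by Kim, Hatzel and Kreutzer~\cite{KHK}.
For the original definition of Johnson, Robertson, Seymour and Thomas~\cite{JRST}, even the case $k=0$ is hard.

\begin{theorem}\label{thm:np}
For every fixed $w\ge7$, it is $\mathsf{NP}$-complete to decide whether a digraph has directed treewidth at most $w$ in the sense of~\cite{JRST}.
\end{theorem}

The proof of Theorem~\ref{thm:np} uses the requirement that bags be non-empty, and does not apply to the variants that allow empty bags.

\subsection{Our methodology}

\begin{itemize}
\item By \textbf{iterative compression}~\cite{RSV} we know an elimination forest for all but a few vertices.
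By working bottom-up, we also know the exact cycle rank of each of its subtrees.
\item We compare this forest with the unknown optimal one.
Outside a \textbf{core} of $\Oh((k+1)4^r)$ vertices, the optimal forest falls into subtrees that have the same vertex sets as subtrees of the known forest.
So we can guess the shape of the core, though not its vertices.
\item Filling the shape with vertices is a \textbf{layout problem} on a bounded number of positions.
The recursive condition on the cycle rank turns into a list of allowed positions for each vertex, because every strongly connected set lies in the known subtree of one of its own vertices.
\item We solve the layout problem by \textbf{directed flow-augmentation}~\cite{KKPW}.
It arranges the candidates for each core vertex in a linear order, along which we can search greedily.
\item For Theorem~\ref{thm:lower} we build a chain of $L$ cliques whose optimal elimination is forced to be a binary search.
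The positions of the cuts simulate $L$ steps of a nondeterministic \textbf{counter program}, while the cycle rank is only $\Oh(\log L)$.
\end{itemize}

\subsection{Related work}

Using a known elimination forest to find an optimal one is also the approach of Nadara, Pilipczuk and Smulewicz~\cite{NPS} for treedepth.
In undirected graphs there are no edges between sibling subtrees, so these can be processed separately.
In digraphs, arbitrarily many arcs may run between them.

Our layout algorithm adapts the algorithm of Kim, Kratsch, Pilipczuk and Wahlstr\"om~\cite{KKPW} for bundled cuts, from which we take the idea of assigning flow paths to bundles and discarding crossing bundles.
Encoding a linear order by layered copies of a graph goes back at least to~\cite{CEM,KMPSW}.
We need a separate budget for each type of bundle, so we give a full proof that uses only flow-augmentation as a black box.

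Bounded cycle rank and bounded circumference are incomparable, as long directed cycles and long bidirected paths show.
Hence Theorem~\ref{thm:main} and the algorithm of~\cite{GMM} generalize DFVS in different directions.
A further generalization forbids fixed subgraphs in the strong components~\cite{NRSS}.
Directed treewidth can be approximated within a constant factor in fixed-parameter time~\cite{JRST,CLMS}.
Our reduction for Theorem~\ref{thm:deletion} encodes choices by cutting bidirected paths, in the spirit of the hardness proofs for \textsc{Directed Multicut}~\cite{PW} and its symmetric version~\cite{OPW}.
A well-known earlier example of a problem in $\mathsf{NP}$ that needs double-exponential time in its natural parameter is \textsc{Edge Clique Cover}~\cite{CPP}.

\medskip\noindent\textbf{Structure of the paper.}
Section~\ref{sec:notions} fixes terminology and Section~\ref{sec:tools} states our tools.
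Section~\ref{sec:algorithm} derives Theorem~\ref{thm:main} from them, and Section~\ref{sec:proofs} proves them.
The three lower bounds are in Section~\ref{sec:reductions}, and open questions in Section~\ref{sec:discussion}.

\section{Notions and Notations}\label{sec:notions}

Digraphs are finite and have no loops; paths and cycles are directed.
We write $n=|V(G)|$ and $[m]=\{1,\dots,m\}$.
A non-empty set $K\subseteq V(G)$ is \emph{strong} if $G[K]$ is strongly connected.
The \emph{strong components} are the maximal strong sets.
In a \emph{topological order} of them, no arc leads from a later to an earlier one.
A \emph{clique} in a digraph has arcs in both directions between any two of its vertices.
ETH states that for some $\varepsilon>0$, 3-SAT with $N$ variables cannot be solved in time $\Oh(2^{\varepsilon N})$~\cite{IP}.

In a rooted forest $F$, every vertex is its own ancestor and descendant, and $F_v$ is the set of descendants of $v$.
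The \emph{depth} of a vertex is its number of ancestors, and the \emph{height} of $F$ is the largest depth.
An \emph{elimination forest} of $G$ is a rooted forest $F$ on $V(G)$ such that
\begin{itemize}
\item the sets $F_u$, for the roots $u$, are the strong components of $G$, and
\item for each $v$, the sets $F_u$, for the children $u$ of $v$, are the strong components of $G[F_v]-v$.
\end{itemize}
Let $\hgt(G)$ be the least height of an elimination forest of $G$.
It is the maximum of $\hgt$ over the strong components.
By the definition of cycle rank, $\crk(G)\le r$ if and only if $\hgt(G)\le r+1$.
A \emph{$d$-ranking} of $G$ is a map $V(G)\to[d]$ under which every strong set has a unique vertex of minimum value.

A \emph{decomposition} of $G$ is a rooted tree whose nodes $t$ carry a \emph{bag} $\beta(t)$ and a \emph{guard} $\gamma(t)$, both subsets of $V(G)$.
The bags are pairwise disjoint and cover $V(G)$, and the guard of the root is empty.
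Writing $V_t$ for the union of the bags in the subtree of $t$, we require for every $t$:
\begin{itemize}
\item[(D)] Each strong component of $G-\gamma(t)$ is contained in $V_t$ or disjoint from $V_t$.
\end{itemize}
Let $\Gamma(t)$ be the union of $\beta(t)$, $\gamma(t)$ and the guards of the children of $t$.
The \emph{width} is $\max_t|\Gamma(t)|-1$.
A decomposition is \emph{arboreal} if all bags are non-empty and every $t$ satisfies the following stronger condition:
\begin{itemize}
\item[(N)] $V_t\cap\gamma(t)=\emptyset$, and no walk in $G-\gamma(t)$ leaves $V_t$ and returns to it.
\end{itemize}
The \emph{directed treewidth} of~\cite{JRST} is the least width of an arboreal decomposition.
All five definitions in~\cite{KHK} imply (D).

\section{Technical Tools}\label{sec:tools}

The lemmas of this section are proved in Section~\ref{sec:proofs}.

\subsection{Properties of Elimination Forests}

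We start with some standard facts.

\begin{lemma}\label{lem:basic}
Let $G$ be a digraph.
\begin{itemize}
\item[(a)] If $F$ is an elimination forest of $G$, then every strong set $K$ contains a vertex $u$ with $K\subseteq F_u$. We call $u$ the \emph{top} of $K$ in $F$.
\item[(b)] $G$ has an elimination forest of height at most $d$ if and only if it has a $d$-ranking. Each can be computed from the other in polynomial time.
\item[(c)] $\hgt(G-X)\le\hgt(G)\le|X|+\hgt(G-X)$ for every $X\subseteq V(G)$.
\end{itemize}
\end{lemma}

The next lemma says that two elimination forests of small height agree, as far as the vertex sets of their subtrees are concerned, just below a part of bounded size.

\begin{definition}
Let $W,S\subseteq V(G)$, and let $F$ and $F^*$ be elimination forests of $G-W$ and $G-S$, respectively.
A vertex $v$ of $F^*$ is \emph{settled} if $F^*_v=F_u$ for some vertex $u$ of $F$.
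The \emph{core} is the set of vertices of $F^*$ that have no settled ancestor in $F^*$.
\end{definition}

\begin{lemma}\label{lem:core}
If $F$ has height at most $h$ and $F^*$ has height at most $d$, then the core has at most $(|S|+|W|)\,2^{h+d}$ vertices.
\end{lemma}

\subsection{Layouts with Slots}

\begin{definition}
Let $G$ be a digraph with a possibly empty list $L(v)\subseteq[m]$ for each vertex $v$, and let $I_1,\dots,I_q$ be non-empty intervals of $[m]$.
A \emph{layout} places every vertex $v$ either
\begin{itemize}
\item at a \emph{position} $a\in L(v)$, in which case we set $J(v)=\{a\}$, or
\item in a \emph{slot} $j\in[q]$, in which case we set $J(v)=I_j$.
\end{itemize}
Each slot may receive at most one vertex, and every arc $(u,v)$ must satisfy
\begin{equation}\label{eq:arc}
\min J(u)\le\max J(v).
\end{equation}
\end{definition}

Note that a position may receive any number of vertices.

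\begin{lemma}\label{lem:layout}
In time $2^{(q+m)^{\Oh(1)}}\cdot\polyn$ one can find a layout or decide that there is none.
\end{lemma}

\subsection{Havens}

For lower bounds on directed treewidth we use the haven argument of~\cite{JRST} in the following form.

\begin{lemma}\label{lem:haven}
Fix a decomposition of $G$, and let $\mathcal X$ consist of all subsets of the sets $\Gamma(t)$.
There is no map $\phi$ that assigns to each $X\in\mathcal X$ a strong component of $G-X$ such that $\phi(X)\subseteq\phi(Y)$ whenever $Y\subseteq X$.
\end{lemma}

\section{Cycle Rank Deletion Algorithm}\label{sec:algorithm}

\subsection{Algorithm Outline}

We call an elimination forest $F$ \emph{annotated} if for each of its vertices $u$ we are given the number $\eta(u)=\hgt(G[F_u])$ and an $\eta(u)$-ranking of $G[F_u]$.
The algorithm solves polynomially many instances of the following problem.

\begin{center}
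\fbox{\begin{tabularx}{0.95\textwidth}{rX}
\multicolumn{2}{l}{\textsc{Forest Compression}\qquad\textit{Parameter:} $k+|W|+h+d$.}\\
\textit{Input:} & A digraph $G$, a non-empty set $W\subseteq V(G)$, an annotated elimination forest $F$ of $G-W$ of height at most $h$, and integers $k\ge0$, $d\ge1$.\\
\textit{Task:} & Find a set $S$ of at most $k$ vertices and a $d$-ranking of $G-S$, if they exist.
\end{tabularx}}
\end{center}

Section~\ref{sec:templates} reduces this problem to finding layouts.
Section~\ref{sec:together} uses it both to compute annotations and to insert the vertices of $G$ one at a time.

\subsection{Reduction to Layouts}\label{sec:templates}

Fix an instance of \textsc{Forest Compression} and let $c=(k+|W|)\,2^{h+d}$.

\begin{definition}
A \emph{template} is a rooted tree $T$ with at least two nodes in which the children of each node are ordered.
Nodes other than the root and the leaves are \emph{inner}.
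For a node $\nu$, let $\delta(\nu)$ be the number of inner nodes among its ancestors.
We require $\delta(\nu)\le d$ for all $\nu$.
\end{definition}

A template $T$ defines a layout instance on $G$.
Identify its leaves with $1,\dots,m$ from left to right, so that the leaves below a node $\nu$ form an interval $I(\nu)$.
There are $k$ slots with interval $[m]$, called \emph{root slots}, and one slot with interval $I(\nu)$ for each inner node $\nu$.
The lists are
\[
L(v)=\emptyset\quad\text{for }v\in W,\qquad
L(v)=\{a\in[m]:\delta(a)+\eta(v)\le d\}\quad\text{for }v\notin W.
\]
We call a layout of this instance a \emph{$T$-layout}.
It places every vertex at a node $\nu$ of $T$, and then $J(v)=I(\nu)$.

\begin{lemma}\label{lem:sound}
From a $T$-layout one can compute a solution of \textsc{Forest Compression} in polynomial time.
\end{lemma}

\begin{proof}
Let $S$ be the set of vertices in root slots, so $|S|\le k$.
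We assign values to the other vertices.
A vertex placed at an inner node $\nu$ gets the value $\delta(\nu)$.
For a leaf $a$, let $V_a$ be the set of vertices at position $a$; it is disjoint from $W$.
Let $K$ be a strong component of $G[V_a]$ and let $u$ be its top in $F$.
Since $u\in V_a$, we have $\eta(u)\le d-\delta(a)$.
Restrict the given ranking of $G[F_u]$ to $K$ and add $\delta(a)$ to all values.
This ranks $G[K]$ with values in $\{\delta(a)+1,\dots,d\}$.

To see that the result is a $d$-ranking of $G-S$, let $K$ be any strong set of $G-S$.
Among the nodes of $T$ that hold a vertex of $K$, consider those that have no other such node as an ancestor.
Their intervals are pairwise disjoint; let $\nu$ be the one with the rightmost interval.
By~\eqref{eq:arc}, no arc of $G[K]$ leads from a vertex placed in the subtree of $\nu$ to a vertex placed elsewhere.
As $K$ is strong, all of $K$ is placed in the subtree of $\nu$.

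If $\nu$ is inner, then the single vertex at $\nu$ belongs to $K$ and has value $\delta(\nu)$, while all other vertices of $K$ have larger values.
If $\nu$ is a leaf, then $K$ lies in one strong component of $G[V_\nu]$.
In both cases $K$ has a unique vertex of minimum value.
\end{proof}

\begin{lemma}\label{lem:complete}
If the instance of \textsc{Forest Compression} has a solution, then there is a $T$-layout for some template $T$ with at most $3c+2$ nodes.
\end{lemma}

\begin{proof}
Let $|S|\le k$, let $F^*$ be an elimination forest of $G-S$ of height at most $d$, and let $C$ be the core.
By Lemma~\ref{lem:core}, $|C|\le c$.
By definition, $C$ is closed under taking ancestors in $F^*$.

Take a new node $\rho$ and regard the roots of $F^*$ as its children.
The template $T$ has root $\rho$ and inner nodes $C$, with the parent relation of $F^*$.
Its leaves are defined as follows.
For $\nu\in C\cup\{\rho\}$, list the children $y$ of $\nu$ in $F^*$ according to a topological order of the strong components $F^*_y$.
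If $i$ of these children are in $C$, they split the remaining ones into $i+1$ consecutive, possibly empty, groups.
Replace each group by one leaf, keeping the order.
This gives $2|C|+1$ leaves, hence $3|C|+2$ nodes.
For $\nu\in C$, the number $\delta(\nu)$ is the depth of $\nu$ in $F^*$, so $T$ is a template.

Put the vertices of $S$ into root slots and each vertex of $C$ into its own slot.
Every other vertex $v$ lies in $F^*_y$ for a unique member $y$ of a group.
Place $v$ at the leaf $a$ of that group.
We check that $a\in L(v)$.
The vertex $y$ is not in $C$ but all its proper ancestors in $F^*$ are, so $y$ is settled: $F^*_y=F_u$ for some $u$.
Hence $v\notin W$ and $F_v\subseteq F_u=F^*_y$.
Since $y$ has depth $\delta(a)+1$ in $F^*$, Lemma~\ref{lem:basic}(c) gives
\[
\eta(v)\le\hgt(G[F^*_y])\le d-\delta(a).
\]

Finally, let $(u,v)$ be an arc.
If $J(u)$ and $J(v)$ intersect, then \eqref{eq:arc} holds.
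Otherwise $u$ and $v$ are placed at incomparable nodes of $T$; let $\nu$ be their lowest common ancestor.
Then $u\in F^*_x$ and $v\in F^*_y$ for distinct children $x,y$ of $\nu$ in $F^*$.
Because of the arc, $x$ precedes $y$ in the topological order.
So $J(u)$ lies to the left of $J(v)$, and \eqref{eq:arc} holds again.
\end{proof}

\begin{theorem}\label{thm:compression}
\textsc{Forest Compression} can be solved in time $2^{c^{\Oh(1)}}\cdot\polyn$, where $c=(k+|W|)\,2^{h+d}$.
\end{theorem}

\begin{proof}
There are $2^{\Oh(c)}$ ordered rooted trees with at most $3c+2$ nodes.
For each one that is a template, apply Lemma~\ref{lem:layout}; here $q+m=\Oh(c)$.
If a layout is found, Lemma~\ref{lem:sound} gives a solution.
If none is found, there is no solution by Lemma~\ref{lem:complete}.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{lemma}\label{lem:annotate}
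An elimination forest $F$ of height at most $h$ can be annotated in time $2^{2^{\Oh(h)}}\cdot\polyn$.
\end{lemma}

\begin{proof}
Process the vertices $u$ bottom-up.
When we reach $u$, the subtrees of its children form an annotated elimination forest of $G[F_u]-u$.
Apply Theorem~\ref{thm:compression} to $G[F_u]$ and this forest with $W=\{u\}$, $k=0$ and $d=1,\dots,h$.
The least successful $d$ is $\eta(u)$, and the call returns an $\eta(u)$-ranking.
The forest $F$ itself is never changed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=r+1$, $V(G)=\{v_1,\dots,v_n\}$ and $G_i=G[\{v_1,\dots,v_i\}]$.
For $i=0,\dots,n$ we compute a set $S_i$ of at most $k$ vertices and an elimination forest of $G_i-S_i$ of height at most $d$.
For $i=0$ both are empty.

Given them for $i-1$, annotate the forest by Lemma~\ref{lem:annotate}.
It is an elimination forest of $G_i-W$ for $W=S_{i-1}\cup\{v_i\}$.
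Apply Theorem~\ref{thm:compression} to $G_i$ with $h=d$.
If there is no solution for $G_i$, then by Lemma~\ref{lem:basic}(c) there is none for $G$.
Otherwise we obtain $S_i$, and Lemma~\ref{lem:basic}(b) gives the forest.
In total there are $\Oh(dn^2)$ calls to Theorem~\ref{thm:compression}, each with $c\le(2k+1)4^{r+1}$.
\end{proof}

\section{Technical Tools Proofs}\label{sec:proofs}

\subsection{Properties of Elimination Forests}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(a) The set $K$ lies in one tree of $F$.
Let $u$ be the deepest vertex with $K\subseteq F_u$.
If $u\notin K$, then $K$ lies in a strong component of $G[F_u]-u$, contradicting the choice of $u$.

(b) By (a), the depth function of an elimination forest is a ranking.
Conversely, given a $d$-ranking, make the vertex of minimum value in each strong component a root, delete it, and recurse.
The values strictly increase from parent to child, so the height is at most $d$.

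(c) A ranking of $G$ restricts to one of $G-X$.
A ranking of $G-X$ extends to $G$ if we add $|X|$ to all values and give the vertices of $X$ the values $1,\dots,|X|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Let $v$ be in the core.
We define a sequence $v=v_1,u_1,v_2,u_2,\dots$ that alternates between the two forests.
\begin{itemize}
\item If $F^*_{v_i}$ meets $W$, stop and choose $z\in F^*_{v_i}\cap W$. Otherwise $F^*_{v_i}$ is a strong set of $G-W$, and we let $u_i$ be its top in $F$.
\item If $F_{u_i}$ meets $S$, stop and choose $z\in F_{u_i}\cap S$. Otherwise $F_{u_i}$ is a strong set of $G-S$, and we let $v_{i+1}$ be its top in $F^*$.
\end{itemize}
By construction,
\[
F^*_{v_1}\subseteq F_{u_1}\subseteq F^*_{v_2}\subseteq F_{u_2}\subseteq\cdots.
\]
Each $v_i$ is thus an ancestor of $v$ in $F^*$, and hence not settled.
So all these inclusions are strict.
In particular, the process stops, the depths of $v_1,v_2,\dots$ in $F^*$ strictly decrease, and so do the depths of $u_1,u_2,\dots$ in $F$.
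Let $D^*\subseteq[d]$ and $D\subseteq[h]$ be the two sets of depths.

We claim that $(z,D,D^*)$ determines $v$.
If the sequence ends with some $v_i$, then $z\in W\setminus S$, and otherwise $z\in S\setminus W$.
So we know to which forest the last element belongs, and it is an ancestor of $z$ in that forest.
Moreover, a top belongs to its set.
Therefore $v_i$ is an ancestor of $u_i$ in $F^*$, and $u_i$ is an ancestor of $v_{i+1}$ in $F$.
An ancestor of a known vertex is determined by its depth, so we can recover the sequence backwards.
There are at most $(|S|+|W|)\,2^h2^d$ triples $(z,D,D^*)$.
\end{proof}

\subsection{Layouts with Slots}

An \emph{$st$-cut} of a digraph $D$ is a set of arcs that meets every path from $s$ to $t$.
For $A\subseteq V(D)\times V(D)$, the network $D+A$ consists of the arcs of $D$ with capacity one and the arcs of $A$ with infinite capacity.

\begin{proposition}[{\cite[Theorem 1.2]{KKPW}}]\label{prop:flow}
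Given a digraph $D$, vertices $s,t$ and an integer $p$, one can compute deterministically in time $2^{\Oh(p^4\log p)}\cdot|V(D)|^{\Oh(1)}$ a family $\mathcal A$ of subsets of $V(D)\times V(D)$ with the following property.
For every inclusion-wise minimal $st$-cut $Z$ of $D$ with $|Z|\le p$, there is an $A\in\mathcal A$ such that $Z$ is a minimum $st$-cut of $D+A$.
\end{proposition}

We first express layouts as cuts.
We may assume $V(G)\neq\emptyset$.
For $v\in V(G)$ and $a\in[m]$, let $\nxt_v(a)$ be the least element of $L(v)\cup\{m+1\}$ that is at least $a$.
The digraph $D$ has vertices $s$, $t$ and, for each $v\in V(G)$, vertices $v^-_1,\dots,v^-_m$ and $v^+_1,\dots,v^+_{m+1}$.
Its arcs are
\begin{itemize}
\item[(i)] $(s,v^-_1)$ and $(v^+_{m+1},t)$ for all $v$;
\item[(ii)] $(v^-_{a+1},v^-_a)$ for all $v$ and $a\in[m-1]$;
\item[(iii)] $(u^+_a,v^-_a)$ for all arcs $(u,v)$ of $G$ and $a\in[m]$;
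\item[(iv)] $e(v,a,b):=(v^-_a,v^+_b)$ for all $v$, $a\in[m]$ and $1\le b\le\nxt_v(a)$.
\end{itemize}
For a slot $j$ and a vertex $v$, the \emph{bundle} $B_j(v)$ consists of the arcs $e(v,a,b)$ with $a\le\max I_j$ and $b>\min I_j$.
It has at most $m^2$ arcs.
A tuple $(v_1,\dots,v_q)$ of not necessarily distinct vertices of $G$ is \emph{good} if $\bigcup_jB_j(v_j)$ is an $st$-cut of $D$.

\begin{lemma}\label{lem:cut}
If there is a layout, then there is a good tuple.
From a good tuple one can compute a layout in polynomial time.
\end{lemma}

\begin{proof}
Given a layout, let $v_j$ be the vertex in slot $j$, or any vertex if the slot is empty.
Let
\[
U=\{s\}\cup\{v^-_a:a\le\max J(v)\}\cup\{v^+_b:b\le\min J(v)\}.
\]
No arc of type (i) or (ii) leaves $U$, and by~\eqref{eq:arc} neither does an arc of type (iii).
Suppose $e(v,a,b)$ leaves $U$, so that $a\le\max J(v)$ and $b>\min J(v)$.
If $v$ were at a position $a'\in L(v)$, then $\nxt_v(a)\le a'<b$ and the arc would not exist.
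So $v$ is in a slot $j$, and the arc is in $B_j(v_j)$.
Thus the tuple is good.

Conversely, let $Z=\bigcup_jB_j(v_j)$ be an $st$-cut, and let $U$ be the set of vertices reachable from $s$ in $D-Z$.
For $v\in V(G)$, let $a=a(v)$ be the largest index with $v^-_a\in U$, which exists by (i), and let $b=\nxt_v(a)$.
We place $v$ so that
\begin{equation}\label{eq:invariant}
a(v)\le\max J(v)\qquad\text{and}\qquad v^+_{\min J(v)}\in U.
\end{equation}

If $e(v,a,b)\notin Z$, then $v^+_b\in U$.
As $t\notin U$, we have $b\le m$, so $b\in L(v)$.
Placing $v$ at position $b$ gives~\eqref{eq:invariant}.

Otherwise there is a slot $j$ with $v_j=v$, $a\le\max I_j$ and $\min I_j<b$.
Choose such a slot with least $\min I_j$, and put $v$ into it.
The arc $e(v,a,\min I_j)$ exists, and by the choice of $j$ it is not in $Z$.
This again gives~\eqref{eq:invariant}.

Slot $j$ receives no vertex other than $v_j$.
For an arc $(u,v)$ of $G$, \eqref{eq:invariant} and (iii) give $v^-_{\min J(u)}\in U$.
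Hence $\min J(u)\le a(v)\le\max J(v)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layout}]
By Lemma~\ref{lem:cut} it suffices to find a good tuple.
If $D$ has no path from $s$ to $t$, every tuple is good, so assume it has one.
The algorithm branches over several guesses and only outputs tuples that are good.
Suppose that a good tuple $(v^*_1,\dots,v^*_q)$ exists.
We describe the branch that is correct for it.
Fix a minimal $st$-cut $Z^*\subseteq\bigcup_jB_j(v^*_j)$.
Its size is at most $p=qm^2$.

\emph{Guessing.}
Apply Proposition~\ref{prop:flow} and guess $A\in\mathcal A$ such that $Z^*$ is a minimum $st$-cut of $D+A$.
Compute a maximum flow in $D+A$, and abandon the branch if its value exceeds $p$.
We obtain a set $\mathcal P$ of $|Z^*|$ paths from $s$ to $t$, no two of which share an arc of $D$.
Each path contains exactly one arc of $Z^*$, and each arc of $Z^*$ is on one of the paths.
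Let $U^*$ be the set of vertices reachable from $s$ in $(D+A)-Z^*$.
On each $P\in\mathcal P$, the vertices before its arc of $Z^*$ are in $U^*$, and the vertices after that arc are not.

For each $P\in\mathcal P$ guess a triple $(j_P,a_P,b_P)$ with $a_P\le\max I_{j_P}$ and $b_P>\min I_{j_P}$ such that the arc of $Z^*$ on $P$ is $e(v^*_{j_P},a_P,b_P)$.
There are at most $p^p$ ways to guess all triples.
Write $e_P(v)=e(v,a_P,b_P)$ and $\mathcal P_j=\{P\in\mathcal P:j_P=j\}$.
For slots with $\mathcal P_j=\emptyset$ we choose $v_j$ arbitrarily and ignore them from now on.

\emph{Ordering the candidates.}
Call $v$ a \emph{$j$-candidate} if for every $P\in\mathcal P_j$ the arc $e_P(v)$ exists and lies on $P$.
In particular, $v^*_j$ is a $j$-candidate.
Each $P\in\mathcal P_j$ orders the $j$-candidates: we write $u<_Pv$ if $e_P(u)$ comes before $e_P(v)$ on $P$.
Call a $j$-candidate $v$ \emph{blocked} if there are a $j$-candidate $u$ and paths $P,Q\in\mathcal P_j$ with
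\[
a_P\ge a_Q,\qquad u<_Pv,\qquad v<_Qu.
\]

\begin{claim}
The candidate $v^*_j$ is not blocked, and all paths of $\mathcal P_j$ order the unblocked $j$-candidates in the same way.
\end{claim}

Indeed, if $v^*_j$ were blocked, we would have $u^-_{a_P}\in U^*$ and $u^-_{a_Q}\notin U^*$.
But arcs of type (ii), which are not in $Z^*$, lead from $u^-_{a_P}$ to $u^-_{a_Q}$, a contradiction.
If two paths order two candidates differently, name the paths so that $a_P\ge a_Q$ and the candidates so that $u<_Pv$.
Then $v$ is blocked.
This proves the claim.
Denote the common order by $\prec_j$.

\emph{Greedy search.}
Start with $v_j$ being the first unblocked $j$-candidate.
We maintain the invariant $v_j\preceq_jv^*_j$ for all $j$.
Let $Z=\{e_P(v_{j_P}):P\in\mathcal P\}$, a subset of $\bigcup_jB_j(v_j)$.
If $Z$ is an $st$-cut of $D$, output $(v_1,\dots,v_q)$.

Otherwise let $R$ be a path from $s$ to $t$ in $D-Z$.
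For $P\in\mathcal P$, let $P^{>}$ be the subpath of $P$ from the head of $e_P(v_{j_P})$ to $t$.
Let $y$ be the first vertex of $R$ that lies on one of these subpaths, say on $Q^{>}$; it exists because $t$ lies on all of them.
By the invariant, every arc of $Z^*\setminus Z$ is an arc of some $P^{>}$.
Hence the part of $R$ up to $y$ avoids $Z^*$, and $y\in U^*$.
So the arc of $Z^*$ on $Q$ comes after $y$, which means $v_j\prec_jv^*_j$ for $j=j_Q$.
Replace $v_j$ by its successor in $\prec_j$ and repeat.
This keeps the invariant.

A branch is abandoned if some slot runs out of candidates, which by the invariant does not happen in the correct branch.
Every branch ends after at most $qn$ steps.
As $|\mathcal A|$ is bounded by the time needed to compute it, the total time is $2^{\Oh(p^4\log p)}\cdot\polyn$.
\end{proof}

\subsection{Havens}

\begin{proof}[Proof of Lemma~\ref{lem:haven}]
Suppose $\phi$ exists.
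Let $t$ be a deepest node with $\phi(\gamma(t))\subseteq V_t$; the root has this property.
Then $\phi(\Gamma(t))\subseteq V_t\setminus\beta(t)$, so $\phi(\Gamma(t))$ meets $V_{t'}$ for a child $t'$ of $t$.
Its superset $\phi(\gamma(t'))$ also meets $V_{t'}$, and is contained in $V_{t'}$ by (D).
This contradicts the choice of $t$.
\end{proof}

\section{Reductions for Cycle Rank and Directed Treewidth}\label{sec:reductions}

\subsection{Cycle Rank Needs Double-Exponential Time}

We go through an intermediate problem on $c$ counters with values in $\{0,\dots,M-1\}$.
An \emph{update} is a tuple $(f^1,\dots,f^c)$ of non-decreasing maps $\{0,\dots,M-1\}\to\{0,\dots,M\}$ with $f^j(0)<M$.
The value $M$ stands for overflow.
A \emph{program of length $L=2^\ell$}, where $\ell\ge2$, has an \emph{instruction} for each $i=2,\dots,L-1$, consisting of three updates $f_{i,1},f_{i,2},f_{i,3}$.
A \emph{run} is a sequence $x_1,\dots,x_{L-1}\in\{0,\dots,M-1\}^c$ such that for each instruction $i$ there is an option $o\in[3]$ with
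\begin{equation}\label{eq:run}
x^j_i\ge f^j_{i,o}(x^j_{i-1})\qquad\text{for all }j\in[c].
\end{equation}

\begin{lemma}\label{lem:program}
Fix $g\ge1$.
From a 3-CNF formula with $N$ variables one can construct, in time $M\cdot N^{\Oh(1)}$, a program with $c=2g$, $M=2^{\lceil N/g\rceil}$ and $L=\Oh(N^3)$ that has a run if and only if the formula is satisfiable.
\end{lemma}

\begin{proof}
We may assume that there are $\Oh(N^3)$ clauses.
After adding dummy variables, split the variables into $g$ blocks of size $B=\lceil N/g\rceil$.
Identify the assignments of a block with $0,\dots,M-1$.
Each block has two counters $y$ and $\bar y$.
Every update below acts on one counter and is the identity on the others.
The program has three phases.
\begin{enumerate}
\item For each block and each $z=0,\dots,B-1$, one instruction offers to add $2^z$ to $y$ or to add $2^z$ to $\bar y$. Results are capped at $M$.
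\item For each clause, one instruction offers an update for each of its literals. It raises the counter $y$ of the literal's block to the least assignment $a\ge y$ that satisfies the literal, or to $M$ if there is none.
\item The first phase is repeated.
\end{enumerate}
We repeat updates to get three per instruction, and append identity instructions to make $L$ a power of two.

Given a satisfying assignment, start from zero.
Use the first phase to write the assignment of each block into $y$, so that $\bar y=M-1-y$.
In the second phase choose true literals, which changes nothing.
In the third phase make the choices opposite to those of the first, so that all counters end at $M-1$.

Conversely, no counter decreases in a run.
For each block, $y+\bar y$ stays between $0$ and $2(M-1)$, and it grows by at least $M-1$ in each of the first and third phases.
So no counter changes in the second phase.
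The values of the counters $y$ during that phase therefore satisfy every clause.
\end{proof}

Given a program, let $p=3c$ and $\kappa=3(\ell p+1)$.
We construct a digraph $G$.
\begin{itemize}
\item For $i\in[L]$, take a clique $K_i$ of size $\kappa$, split into parts $K_{i,1},K_{i,2},K_{i,3}$ of size $\ell p+1$. For $i<L$, add all arcs from $K_i$ to $K_{i+1}$.
\item For $i\in[L-1]$, $o\in[3]$ and $j\in[c]$, take a new path $P=P^j_{i,o}$ with vertices $P[0],\dots,P[M-1]$ in this order. Add all arcs from $K_{i+1,o}$ to $P[0]$ and from $P[M-1]$ to $K_i$. Accordingly, write $P[-1]=K_{i+1,o}$ and $P[M]=K_i$. The $p$ paths with index $i$ form \emph{layer $i$}.
\item For each instruction $i$, all $o,o'\in[3]$, $j\in[c]$ and $0\le a<M$, add all arcs from $P^j_{i-1,o}[a-1]$ to $P^j_{i,o'}[f^j_{i,o}(a)]$. These are the \emph{cross arcs} of instruction $i$.
\end{itemize}
Since $f^j_{i,o}(0)<M$, no loops arise.

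\begin{lemma}\label{lem:forward}
If the program has a run, then $\hgt(G)\le\ell p+\kappa$.
\end{lemma}

\begin{proof}
Let $S_i$ consist of the $p$ vertices $P^j_{i,o}[x^j_i]$.
Let $U_i$ consist of $K_i$, the vertices before $S_{i-1}$ on the paths of layer $i-1$, and the vertices after $S_i$ on the paths of layer $i$, as far as these layers exist.
The sequence $U_1,S_1,U_2,\dots,S_{L-1},U_L$ partitions $V(G)$.
The cross arcs of instruction $i$ lead from $U_{i-1}\cup S_{i-1}\cup U_i$ to $U_i\cup S_i\cup U_{i+1}$.
So the only arcs that go backwards in the sequence lead from $U_{i+1}$ to $S_i$ or from $S_i$ to $U_i$.
Hence after deleting any $S_i$, no strong set has vertices on both sides of it.
Deleting the middle set and recursing on both halves, Lemma~\ref{lem:basic}(c) gives
\[
\hgt(G)\le\ell p+\max_i\hgt(G[U_i]).
\]

Fix $i$.
Let $o$ be an option satisfying~\eqref{eq:run}, or any option if $i\in\{1,L\}$, and let $v\in K_{i,o}$.
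It suffices to show that $G[U_i]-(K_i\setminus\{v\})$ is acyclic, as then $\hgt(G[U_i])\le\kappa$.
The layers alone induce an acyclic digraph, so any cycle contains $v$.
Starting at $v$, it follows a possibly empty initial part of some $P^j_{i-1,o}$ and then takes a cross arc from $P^j_{i-1,o}[a-1]$ to $P^j_{i,o'}[f^j_{i,o}(a)]$.
For $i\in\{1,L\}$ there is no such arc.
Otherwise, since both ends are in $U_i$, we have $a\le x^j_{i-1}$ and $f^j_{i,o}(a)>x^j_i$.
As $f^j_{i,o}$ is non-decreasing, this contradicts~\eqref{eq:run}.
\end{proof}

\begin{lemma}\label{lem:backward}
If $\hgt(G)\le\ell p+\kappa$, then the program has a run.
\end{lemma}

\begin{proof}
Let $F$ be an elimination forest of height at most $\ell p+\kappa$.
By Lemma~\ref{lem:basic}(a), any two vertices of $K_i$ are comparable in $F$.
Let $v_i$ be the deepest vertex of $K_i$, and let $A_i$ be the set of its ancestors.
Then $K_i\subseteq A_i$ and
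\begin{equation}\label{eq:budget}
|A_i\setminus K_i|\le\ell p.
\end{equation}
For $i<L$ let $Y_i=A_i\cap A_{i+1}$.

First we show that $Y_i$ meets every path $P=P^j_{i,o}$ of layer $i$.
By~\eqref{eq:budget} there is a vertex $y\in K_{i+1,o}\setminus A_i$.
Also $v_{i+1}\notin A_i$, since otherwise $K_{i+1}\subseteq A_i$, and likewise $v_i\notin A_{i+1}$.
The set $V(P)\cup\{v_i,v_{i+1},y\}$ is strong.
Its top belongs to $Y_i$, so it is none of $v_i,v_{i+1},y$ and must lie on $P$.

Next we build a binary tree with leaves $1,\dots,L$ by splitting the interval $[L]$ recursively.
For an interval $J$ with $|J|\ge2$, choose $z$ with $z,z+1\in J$ and $|Y_z|$ minimum.
Label the current node with layer $z$, and split $J$ between $z$ and $z+1$.
Any two consecutive sets $A_i,A_{i+1}$ with $i,i+1\in J$ have the same vertices at depths $1,\dots,|Y_z|$.
Hence $Y_z\subseteq A_i$ for all $i\in J$.
So $A_i$ meets all $p$ paths of every layer that appears above leaf $i$.

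By~\eqref{eq:budget}, at most $\ell$ layers appear above each leaf.
As there are $2^\ell$ leaves, exactly $\ell$ layers appear above each.
Thus $A_i\setminus K_i$ consists of exactly one vertex from each path of these $\ell$ layers.
This has two consequences.
First, $v_i$ has depth $\ell p+\kappa$, so it is a leaf of $F$.
Second, since layer $i$ appears above both $i$ and $i+1$, the sets $A_i$ and $A_{i+1}$ meet each path of layer $i$ in the same single vertex, namely the one in $Y_i$.

Define $o_i$ by $v_i\in K_{i,o_i}$, and let $x^j_i$ be the index of the vertex of $Y_i$ on $P^j_{i,o_{i+1}}$.
Suppose that~\eqref{eq:run} fails for some $i$, $j$ and $o=o_i$.
With $a=x^j_{i-1}$, we then have $f^j_{i,o_i}(a)>x^j_i$.
Go from $v_i$ along $P^j_{i-1,o_i}$ up to index $a-1$, take the cross arc to index $f^j_{i,o_i}(a)$ of $P^j_{i,o_{i+1}}$, and follow that path back to $v_i$.
This cycle has at least two vertices, and it meets $A_i$ only in $v_i$.
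So its top is $v_i$, contradicting that $v_i$ is a leaf.
Hence $x_1,\dots,x_{L-1}$ is a run.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose there is an algorithm with run time $2^{2^{o(r)}}\cdot n^b$, where $b\ge3$.
Let $\varepsilon>0$ and $g=\lceil2b/\varepsilon\rceil$.
By Lemmas~\ref{lem:program}--\ref{lem:backward}, a formula with $N$ variables is satisfiable if and only if the resulting digraph has cycle rank at most
\[
r=\ell p+\kappa-1=24g\ell+2=\Oh(\log N).
\]
This digraph has $n\le L(\kappa+pM)=2^{N/g}N^{\Oh(1)}$ vertices and can be built in time $\Oh(n^3)$.
So we can decide satisfiability in time $2^{N^{o(1)}}\cdot2^{\varepsilon N/2}N^{\Oh(1)}=\Oh(2^{\varepsilon N})$.
Since $\varepsilon$ was arbitrary, ETH fails.
\end{proof}

\subsection{Deletion to Bounded Directed Treewidth}

\begin{proof}[Proof of Theorem~\ref{thm:deletion}]
We reduce from \textsc{Clique}, which is $\mathsf{W}[1]$-hard and has no $f(k)\cdot n^{o(k)}$-time algorithm under ETH~\cite{CHKX}.
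Let $H$ be an undirected graph on $[N]$.
In polynomial time we construct a digraph $G$ such that $H$ has a clique of size $k$ if and only if deleting at most $3k$ vertices from $G$ leaves directed treewidth at most $w$.

\emph{Construction.}
Take three vertices $h_1,h_2,h_3$.
For each $i\in[k]$ take three bidirected paths, called \emph{rails}: $X_i$ from $h_1$ to $h_2$, $Y_i$ from $h_2$ to $h_3$, and $Z_i$ from $h_1$ to $h_3$.
Each rail $R$ has $N$ new inner vertices, and its vertices are $R[0],\dots,R[N+1]$ in this order.
A \emph{test} $\langle p,p'\mid q,q'\rangle$ is a new clique on $w+1$ vertices.
Of these, $w$ have an arc from $p$ and an arc to $p'$, and the last has an arc from $q$ and an arc to $q'$.
We call $p,p',q,q'$ its \emph{anchors}.
We add the following tests, where $i,j\in[k]$ and $a,b\in[N]$:
\begin{itemize}
\item[(T0)] two copies of $\langle R[1],R[N]\mid R[1],R[N]\rangle$ for each rail $R$;
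\item[(T1)] $\langle h_1,X_i[a]\mid h_1,Z_i[b]\rangle$ whenever $a+b=N$;
\item[(T2)] $\langle X_i[a+1],Y_i[a-1]\mid X_j[b+1],Y_j[b-1]\rangle$ whenever $i<j$ and $ab\notin E(H)$, including $a=b$;
\item[(T3)] $\langle Y_i[a],h_3\mid Z_i[b],h_3\rangle$ whenever $a+b=N+2$.
\end{itemize}

\emph{From a deletion set to a clique.}
Let $|S|\le3k$, and suppose that $G-S$ has a decomposition of width at most $w$.
We use only (D).
We claim:
\begin{itemize}
\item[($*$)] If a test $Q$ avoids $S$, then no strong set $B$ of rail vertices in $G-S$ contains all its anchors.
\end{itemize}
Otherwise, $B$ and the singletons of $Q$ are $w+2$ disjoint strong sets, any two of which have a strong union.
A set $X$ of at most $w+1$ vertices misses at least one of them, and all those that it misses lie in one strong component $\phi(X)$ of $G-S-X$.
This contradicts Lemma~\ref{lem:haven}.

By ($*$), for each of the $3k$ rails, $S$ contains an inner vertex of the rail or meets both of its tests (T0).
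So $S$ consists of exactly one inner vertex of each rail.
Let $x_i,y_i,z_i\in[N]$ be their indices on $X_i,Y_i,Z_i$.
What remains of the rails are three bidirected trees with vertex sets $B_1,B_2,B_3$, where $h_c\in B_c$.

If $x_i+z_i\ge N+2$, then the test (T1) with $a=x_i-1$ has all anchors in $B_1$.
If $y_i+z_i\le N$, then the test (T3) with $a=y_i+1$ has all anchors in $B_3$.
So ($*$) gives $x_i\le N+1-z_i\le y_i$.
Hence $X_i[x_i+1]$ and $Y_i[x_i-1]$ are in $B_2$ for every $i$.
By ($*$) again, there is no test (T2) for $i<j$ with $a=x_i$ and $b=x_j$.
Thus $x_1,\dots,x_k$ form a clique of size $k$ in $H$.

\emph{From a clique to a deletion set.}
Let $a_1,\dots,a_k$ form a clique.
Let $S$ consist of the vertices $X_i[a_i]$, $Y_i[a_i]$ and $Z_i[N+1-a_i]$, and define $B_1,B_2,B_3$ as before.
Say that the vertices of $B_c$ have \emph{level} $c$.
For $c\in[3]$, a test of type (T$c$) is entered only from levels at most $c$ and left only to levels at least $c$.
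A test of type (T0) can only lead from a level to a strictly higher one.
Therefore the strong components of $G-S$ are single tests and three sets $C_1,C_2,C_3$, where $C_c$ consists of $B_c$ and some tests of type (T$c$).

No test of type (T$c$) has all its anchors in $B_c$.
For (T1) this would require $a+b\le N-1$, for (T3) it would require $a+b\ge N+3$, and for (T2) it would require $a=a_i$ and $b=a_j$.
So every test $Q\subseteq C_c$ has a vertex $v_Q$ with no arc from $C_c\setminus Q$ or no arc to $C_c\setminus Q$.
Call the paths of $G[B_c]-h_c$ \emph{legs}.
Within $C_c$, every leg has no arcs to tests or no arcs from tests.
The former holds for $c=1$ and for the legs of $B_2$ on rails $Y_i$; the latter holds for all other legs.

We decompose $G[C_c]$ as follows.
The root has bag $\{h_c\}$.
Every leg vertex has its own bag; its neighbor towards $h_c$ gives both its parent and its guard.
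For each test $Q\subseteq C_c$, the root has a child with bag $Q\setminus\{v_Q\}$ and guard $\{h_c\}$.
This node has a child with bag $\{v_Q\}$ and guard $Q\setminus\{v_Q\}$.
All sets $\Gamma(t)$ have size at most $w+1$.

We verify (N).
After deleting the respective guard, an end segment of a leg, or a vertex $v_Q$, has no entering arcs or no leaving arcs.
A walk in $G[C_c]-h_c$ that leaves a test enters a leg with no arcs to tests, and so cannot return.

Finally, give each remaining test a single bag.
Attach these nodes and the roots for $C_2$ and $C_3$ to the root for $C_1$, with empty guards.
A walk that leaves a strong component never returns, so this is an arboreal decomposition of $G-S$ of width at most $w$.
Moreover, for every non-root node $t$, the set $V_t$ is a strong component of $G-S-\gamma(t)$, and $\gamma(t)$ lies in the bag of the parent of $t$.
Hence the decomposition satisfies all five definitions in~\cite{KHK}.
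\end{proof}

\subsection{Recognizing Bounded Directed Treewidth}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
An arboreal decomposition has at most $n$ nodes, so the problem is in $\mathsf{NP}$.
We reduce from \textsc{Monotone 3-SAT}~\cite{GJ}, in which each clause has three literals, not necessarily distinct, that are all positive or all negative.
Replace the formula by the conjunction of $w$ copies of it on disjoint sets of variables.

\emph{Construction.}
Take a set $H=H_+\cup H_-\cup H_0$ of $w-1$ \emph{hubs}, where $|H_+|=|H_-|=3$ and $|H_0|=w-7$.
Every hub has an arc to every other vertex of $G$.
For each clause take four \emph{tokens}, each with arcs to all of $H_+$ if the clause is positive and to all of $H_-$ otherwise.
The six pairs of these tokens form three perfect matchings.
Label both pairs of the $i$-th matching with the $i$-th literal of the clause.
Whenever a pair $e$ is labeled $x$ and a pair $f$ is labeled $\neg x$, add a clique $Q_{e,f}$ on three vertices with all arcs to $e\cup f\cup H_0$.

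\emph{From an assignment to a decomposition.}
In each clause choose a true literal, and call the four pairs outside its matching \emph{used}.
They form a 4-cycle, so we can assign to each used pair a different token contained in it.
The root has bag $H$.
For each token $y$, it has a child with bag $\{y\}$ and guard $H$.
For each $Q_{e,f}$, one of $e,f$ has a false label and is therefore used.
If this is $e$, attach a node with bag $Q_{e,f}$ and guard $e\cup(H\setminus H_+)$ to the node of the token assigned to $e$.
Otherwise do the same with $f$ and $H_-$.

All sets $\Gamma(t)$ have size at most $w+1$.
For every non-root node $t$, an arc of $G-\gamma(t)$ that leaves $V_t$ ends in a token with no outgoing arcs in $G-\gamma(t)$.
So (N) holds.

\emph{From a decomposition to an assignment.}
Consider an arboreal decomposition of width at most $w$.
Now call a pair $e$ \emph{used} if $\Gamma(t)=H\cup e$ for some node $t$, and fix such a node $t_e$.

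Suppose that for some $Q=Q_{e,f}$ neither $e$ nor $f$ is used.
We define a map $\phi$ on the subsets $X$ of the sets $\Gamma(t)$.
If $H\not\subseteq X$, let $\phi(X)$ be the strong component of $G-X$ containing $H\setminus X$.
If $H\subseteq X$, then $|X\setminus H|\le2$, and we let $\phi(X)$ be the one containing $Q\setminus X\neq\emptyset$.
For $Y\subseteq X$, the inclusion $\phi(X)\subseteq\phi(Y)$ is clear unless $H\subseteq X$ and $H\not\subseteq Y$.
In that case $X$ contains neither all of $e$ nor all of $f$, since they are not used.
So in $G-Y$ the set $Q\setminus X$ reaches every remaining hub, either directly or through a token, and the hubs have arcs back to it.
Thus $\phi(X)\subseteq\phi(Y)$ here as well, contradicting Lemma~\ref{lem:haven}.
Hence no two unused pairs have complementary labels.

The nodes $t_e$ are distinct, and at most $w-1$ bags contain a hub.
So in one of the $w$ copies of the formula, every used pair $e$ has $\beta(t_e)\subseteq e$.
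Bags are non-empty and disjoint, so each clause of this copy has at most four used pairs.
Choose an unused pair in each of its clauses and make its label true.
These choices are consistent, and they satisfy the original formula.
\end{proof}

\section{Discussion}\label{sec:discussion}

Cycle rank is fixed-parameter tractable, and under ETH the best possible dependence on the parameter is $2^{2^{\Theta(r)}}$.
Vertex deletion is thus tractable both for bounded cycle rank and, by~\cite{GMM}, for bounded circumference, while it is $\mathsf{W}[1]$-hard already for directed treewidth one.

Three questions remain.
First, Theorem~\ref{thm:lower} concerns exact computation.
Can cycle rank be approximated within a constant factor in time $2^{r^{\Oh(1)}}\cdot\polyn$?
Second, is it fixed-parameter tractable to decide whether $r$ rounds of elimination suffice to destroy all cycles longer than $\ell$, with parameter $r+\ell$?
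Third, Theorem~\ref{thm:np} relies on non-empty bags.
Is computing directed treewidth fixed-parameter tractable when empty bags are allowed?

\end{document}
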